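# Coexistence in Lotka–Volterra systems is undecidable, with or without noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an integer $n$ for which no algorithm decides, from a positive rational $n\times n$ matrix $A$, whether the competitive system $\dot X_i=X_i(1-(AX)_i)$ is permanent. The same holds for stochastic persistence, and for the existence of a coexistence attractor, when the growth rates are perturbed by white noise or by centred ergodic bounded noise. The examples are robust, and no test built from finitely many algebraic or exponential inequalities in the invasion rates is correct even for generic $A$. The construction also proves the conjectures of Gamarnik and Katz that positive recurrence of reflecting Brownian motion in an orthant, and global stability of its fluid model, are undecidable.

## 1. Introduction

Cruzado-Quispe, López-de-la-Cruz and Seminario-Huertas [7] study a predator and its prey in a bounded random environment. They show that the sign of one explicit number, the ergodic invasion exponent, decides whether the species coexist. A central aim of persistence theory is to find such a test for communities of any size. We prove that none exists, already for the competitive Lotka–Volterra system

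$$\log X(t)=\log X(0)+t\mathbf 1-A\int_0^tX(s)\,ds+N(t),\qquad X(t)\in(0,\infty)^n. \tag{1}$$

Here $A$ has positive entries and $N$ is continuous with $N(0)=0$. For $N=0$, this is $\dot X_i=X_i(1-(AX)_i)$.

A *noise* is a continuous process $(N(t))_{t\in\mathbb R}$ with $N(0)=0$ and stationary increments, such that $N(t)/t\to0$ almost surely as $|t|\to\infty$. Brownian motion is a noise. So is the integral of any bounded, centred, stationary ergodic process, such as the fluctuation used in [7]. We consider four standard notions of coexistence.

- **(P1) Permanence.** For $N=0$, some compact subset of $(0,\infty)^n$ eventually contains every solution.
- **(P2) Persistence in probability.** For each $\epsilon>0$ there is a compact $\mathcal K\subset(0,\infty)^n$ with $\liminf_t\mathbb P(X(t)\in\mathcal K)\ge1-\epsilon$ for every initial state.
- **(P3) Coexistence attractor.** There is a compact random pullback attractor in $(0,\infty)^n$ that attracts all compact subsets of $(0,\infty)^n$.
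- **(P4) Stationary coexistence.** For nondegenerate Brownian $N$, there is a stationary distribution on $(0,\infty)^n$.

### Previous results

Positivity of a weighted sum of invasion rates is sufficient for coexistence [3, 10, 13, 18]. Criteria that are also necessary are known in special classes. Hening, Nguyen and Schreiber [11] classify generic stochastic three-species systems by their invasion rates and conjecture that the scheme extends to higher dimensions. Hofbauer and Schreiber [12] treat deterministic systems with an acyclic invasion graph. Ramirez Osorio [17] treats Volterra–Lyapunov stable matrices, and notes that no necessary and sufficient criterion is known for general interactions.

On the negative side, reachability is undecidable for replicator dynamics [1]. Stability is undecidable for saturated linear maps [4] and, by recent work, for polynomial vector fields [16, 19] and signed Hawkes processes [2]. These results do not decide the question of coexistence. In particular, the standard embedding of a polynomial system in a Lotka–Volterra system generally has a singular matrix, which rules out permanence.

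The closest result concerns queueing. Gamarnik and Katz [9] proved that stability of the linear Skorokhod problem *from a given initial state* is undecidable, with the dimension as part of the input. They conjectured three extensions: to stability from all initial states, to positive recurrence of reflecting Brownian motion, and to a fixed dimension. Explicit criteria are known up to dimension three [5].

### New results

We write $|\cdot|$ for the maximum norm and the induced matrix norm. Logarithms, minima, maxima, and positive and negative parts of vectors are taken coordinatewise.

A positive matrix $A_0$ has **robust coexistence** if there are $\delta,C>0$ such that, for $|A-A_0|\le\delta$ and every path $N$, every solution of (1) satisfies

$$|\log X(t)|\le C+C\sup_{0\le s\le t}\bigl(|N(t)-N(s)|-\delta(t-s)\bigr)\qquad\text{for }t\ge C|\log X(0)|. \tag{2}$$

It has **robust extinction** if there are $\delta>0$ and $z^*\in\mathbb R^n_+$ such that

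$$\min_iX_i(t)\le e^{-\delta(H+t)}\qquad\text{for all }t\ge0 \tag{3}$$

whenever $|A-A_0|\le\delta$, $H\ge1/\delta$, $|\log X(0)+Hz^*|\le\delta H$, and $|N(t)|\le\delta(H+t)$ for all $t\geq0$.

**Theorem 1.** *There is an integer $n$ such that each of (P1)–(P4), for any fixed choice of the noise, is an undecidable property of a positive rational $n\times n$ matrix. More strongly, no decidable set of such matrices contains all those with robust coexistence and none of those with robust extinction.*

**Theorem 2.** *For the same $n$, let $\mathcal E$ be a semialgebraic set of $n\times n$ matrices, or more generally a set definable in an o-minimal expansion of the real field. Then there is a nonempty open set of positive matrices on which the test "$A\in\mathcal E$" gives the wrong answer for each of (P1)–(P4).*

Invasion rates at the boundary equilibria of (1) are rational functions of $A$. Theorem 2 therefore covers every test built from them with finitely many arithmetic operations, exponentials, logarithms, inequalities and real quantifiers [22]. The three-species criteria of [11] are of this kind, so they have no analogue in dimension $n$, even after a null set of matrices is discarded.

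**Theorem 3.** *For the same $n$, take drift $-\mathbf 1$ and a positive rational reflection matrix. The following are undecidable:*

1. *positive recurrence of semimartingale reflecting Brownian motion in $\mathbb R^n_+$, for any fixed nonsingular covariance;*
2. *whether every fluid path tends to $0$;*
3. *whether every fluid path from a given rational point tends to $0$.*

This proves all three conjectures of [9]. The dimension $n$ is large and we have not tried to reduce it. Our results say nothing about four or five species, or about purely qualitative versions of the conjecture in [11].

### Method

On a logarithmic scale, (1) follows a linear Skorokhod problem (§2). This is the fluid-limit method of queueing theory [8], and a related limit for replicator dynamics appears in [14]. We show that Skorokhod problems with positive matrices contain all relay systems (§3). We then construct a homogeneous map that contracts or expands according to the outcome of a computation (§4). It uses the stack encoding of [20], and ideas from [4, 15] for dealing with invalid configurations.

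The main step is a relay circuit that iterates this map *from every initial state*, along every solution, including sliding ones (§5). As in [9], the circuit is driven by a clock.

## 2. From fluid paths to populations

Let $A$ be positive and $\zeta\ge0$. A continuous function $z$ on $[0,T]$ or $[0,\infty)$ is a *$\zeta$-path* of $A$ if there is a continuous nondecreasing $y$ with $y(0)=0$ such that

$$|z(t)-z(0)+t\mathbf 1-Ay(t)|\le\zeta,\qquad z_i(t)\ge-\zeta,$$

and $y_i(t)-y_i(s)\le\zeta$ whenever $z_i>\zeta$ on $(s,t)$. A *fluid path* is a $0$-path on $[0,\infty)$. These are the solutions of the linear Skorokhod problem with drift $-\mathbf 1$ and reflection matrix $A$.

Considering the first and last times in $[s,t]$ at which $z_i\le\zeta$ gives

$$y_i(t)-y_i(s)\le (t-s+4\zeta)/a_{ii}+2\zeta .$$

Thus fluid paths are Lipschitz, and the Arzelà–Ascoli argument gives the following.

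**Compactness.** Let $z^k$ be a $\zeta_k$-path of $A_k$ on $[0,T_k]$. If $\zeta_k\to0$, $A_k\to A$, $T_k\to\infty$ and $z^k(0)$ is bounded, then a subsequence converges locally uniformly to a fluid path of $A$.

We use two terms for fluid paths, and later for solutions of relay systems.

- A system is **draining** if there is $T\geq1$ such that every path has $z(t)=0$ for $t\ge T|z(0)|$.
- It is **escaping** if there are a state $z^*\ne0$ and $\varrho>0$ such that every path with $|z(0)-z^*|\le\varrho$ never vanishes and satisfies $z(t_j)/\lambda_j\to z^*$ for some $t_j,\lambda_j\to\infty$.

**Proposition 4.** *If $A_0$ is draining, it has robust coexistence. If $A_0$ is escaping, it has robust extinction.*

*Proof.* Put $Z=-\log X$ and $Y(t)=\int_0^tX$, so that

$$Z(t)=Z(0)-t\mathbf 1+AY(t)-N(t). \tag{4}$$

Let $\operatorname{osc}$ be the oscillation of $N$ on $[s,t]$. Uniformly for $A$ near $A_0$,

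$$\begin{aligned}
|Z(t)^-|&\le\max\{|Z(s)^-|,C\}+\operatorname{osc},\\
|Z(t)^-|&\le C+\operatorname{osc}\qquad\text{if }t\ge s+1,\\
|Z(t)|&\le C\bigl(|Z(s)|+t-s+\operatorname{osc}\bigr).
\end{aligned} \tag{5}$$

The first bound holds because $Z_i$ has positive drift when $a_{ii}e^{-Z_i}>1$. For the second, integrate $\frac d{dt}e^{Z_i+t+N_i}\ge a_{ii}e^{t+N_i}$ over $[t-1,t]$. For the third, $a_{ii}Y_i$ increases by at most $|Z(s)|+t-s+\operatorname{osc}$ up to the last time at which $Z_i\le0$, and afterwards $\dot Y_i\le1$.

Also $\dot Y_i\le e^{-H/k}$ when $Z_i>H/k$. Hence for each $k$ there is $H_*\ge1$ with the following property.

$(\star)$ Suppose $H\ge H_*$, $|Z(s)^-|\le H/(2k)$, and $N$ oscillates by at most $H/(8k)$ on $[s,s+kH]$. Then $Z(s+H\,\cdot)/H$ is a $1/k$-path of $A$ on $[0,k]$, and $|Z^-|\le H/(4k)$ on $[s+1,s+kH]$.

Below, a "$1/k$-path" means one on $[0,k]$, of a matrix within $1/k$ of $A_0$.

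*Draining case.* By compactness, there is $k\ge T$ such that every $1/k$-path with $|z(0)|\le1$ has $|z(T)|\le1/2$. Put $\|Z\|=\max\{|Z|,2k|Z^-|\}$. Apply $(\star)$ with $N$ frozen after time $s+TH$. If $H\ge H_*$ and $N$ oscillates by at most $H/(8k)$ on $[s,s+TH]$, we obtain

$$\|Z(s)\|\le H\quad\Longrightarrow\quad\|Z(s+TH)\|\le H/2.$$

Take $\delta=1/(64kT)$ and $t\ge2T\|Z(0)\|$, and let $R$ be the supremum in (2). Set $H_j=2^{-j}t/(2T)$ and $t_j=t-2TH_j$. The oscillation of $N$ on $[t_j,t]$ is at most $2R+H_j/(16k)$. By induction, $\|Z(t_j)\|\le H_j$ up to and including the first $j$ with $H_j<\max\{H_*,32kR\}$. The last bound in (5), applied on $[t_j,t]$, gives (2).

*Escaping case.* By compactness, there is $k$ such that every $1/k$-path with $|z(0)-z^*|\le\varrho$ admits $\tau\in[1,k]$ and $\lambda\ge2$ with

$$|z(\tau)-\lambda z^*|\le\lambda\varrho,\qquad \max_iz_i\ge1/k\ \text{ on }[0,\tau].$$

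Take $\delta=\min\{\varrho,1/H_*,1/(48k^2)\}$. Start with $t_0=0$ and $H_0=H$, and apply $(\star)$ repeatedly, setting $t_{j+1}=t_j+\tau H_j$ and $H_{j+1}=\lambda H_j$. By induction $t_j\le kH_j$. So $H+t\le3kH_j$ for $t\le t_j+kH_j$, and the hypotheses of $(\star)$ hold at every stage. On $[t_j,t_{j+1}]$ we get $\max_iZ_i(t)\ge H_j/k\ge\delta(H+t)$, which is (3). ∎

The escaping case applies unchanged to a *reflected* solution of (4), meaning one with $Z\ge0$ and with $Y_i$ nondecreasing and increasing only when $Z_i=0$. For such a solution $(\star)$ is immediate.

## 3. Relay systems are fluid paths

Let $\operatorname{Sgn}(a)=\{a/|a|\}$ for $a\ne0$, and $\operatorname{Sgn}(0)=[-1,1]$. A *relay system* in $\mathbb R^d$ is

$$\dot x=c+W\sigma,\qquad \sigma_i(t)\in\operatorname{Sgn}(x_i(t))\quad\text{for a.e. }t\ge0. \tag{6}$$

Solutions are absolutely continuous, with measurable signals $\sigma$. They need not be unique. They are uniformly Lipschitz, and locally uniform limits of solutions are solutions, by weak-$*$ compactness of the signals. We often use that a Lipschitz function has derivative zero almost everywhere on its zero set.

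Multiplying $c$ and $W$ by the same positive number only rescales $x$. We may therefore assume $|c|,|W|\le1/(100n)$, where $n=2d$. Put

$$\tilde c=(\mathrm{Id}+W)^{-1}c,\qquad \tilde W=(\mathrm{Id}+W)^{-1}W,\qquad b=\binom{\mathbf 1+\tilde c}{\mathbf 1-\tilde c},$$

$$Q=\begin{pmatrix}\mathrm{Id}-\tilde W&\mathrm{Id}+\tilde W\\ \mathrm{Id}+\tilde W&\mathrm{Id}-\tilde W\end{pmatrix}+\frac1{4n}\,b\mathbf 1^{\mathsf T},\qquad A=\operatorname{diag}(b)^{-1}Q. \tag{7}$$

Since $|\tilde c|,|\tilde W|\le1/(50n)$, the matrices $Q$ and $A$ are positive, and $Q_{ii}\ge1$.

**Proposition 5.** *If (6) is draining, so is $A$. If (6) is escaping, so is $A$.*

*Proof.* Let $z$ be a fluid path of $A$. Write $\operatorname{diag}(b)z=(z^1,z^2)$ and $y=(y^1,y^2)$. We have $0\le\dot y_i\le1/a_{ii}\le2$. Hence the new time $\tau=t-\frac1{4n}\sum_iy_i$ satisfies $1/2\le\dot\tau\le1$. Denoting derivatives in $\tau$ by primes, we get

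$$(z^1)'=-\mathbf 1+(y^1+y^2)'-\nu,\qquad (z^2)'=-\mathbf 1+(y^1+y^2)'+\nu,$$

where $\nu=\tilde c+\tilde W(y^1-y^2)'$ and $|\nu|\le1/2$.

While $\min\{z_i^1,z_i^2\}$ is positive, it decreases at rate at least $1/2$. So it reaches zero within twice its initial value, and then stays zero. Once this has happened for every $i$, put

$$x=(z^2-z^1)/2,\qquad \sigma=(y^1-y^2)'-\nu.$$

Then $(z^1,z^2)=(2x^-,2x^+)$ and $x'=\nu=c+W\sigma$. We check the sign condition.

- Where $x_i>0$, we have $(y_i^2)'=(z_i^1)'=0$, so $\sigma_i=1$.
- Where $x_i<0$, we have $(y_i^1)'=(z_i^2)'=0$, so $\sigma_i=-1$.
- Almost everywhere on $\{x_i=0\}$, we have $\nu_i=0$ and $(y_i^1+y_i^2)'=1$, so $|\sigma_i|\le1$.

Thus $x$ solves (6), which proves the draining case.

In the escaping case, take $z^*=\operatorname{diag}(b)^{-1}(2(x^*)^-,2(x^*)^+)$. If $z(0)$ is close to $z^*$, the initial transient is short. So $z$ does not vanish during it, and $x$ is close to $x^*$ when it ends. ∎

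## 4. A homogeneous map that runs a machine

### 4.1 The supervisor

Fix a deterministic machine $U$ with two binary stacks. It starts with an input word on the first stack and with the second empty. In each step it reads its state and the two top symbols, each of which is 0, 1 or "empty". It then changes state and pushes, pops or leaves each stack. It never pops an empty stack. It has halting states *accept* and *reject*, both distinct from its initial state.

Such machines simulate Turing machines. Using Kleene's pair of recursively inseparable sets on words beginning with 1, we choose $U$ so that:

- **(U1)** no decidable set contains every accepted word and no rejected word;
- **(U2)** the word $0^k$ is accepted for even $k$ and rejected for odd $k$.

For an input $w$, we run $U$ under a *supervisor*. The supervisor has two further stacks, a *counter* and a *tally*, and two modes. It starts in carry mode, with these two stacks empty and $U$ initialised on $w$.

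In *carry mode* it applies the first relevant rule.

1. If $U$ has accepted, there is no move.
2. If $U$ has rejected, return to the starting configuration in one move.
3. If the counter's top symbol is 1, pop it, push 0 on the tally, and run one step of $U$.
4. Otherwise, pop the counter if its top symbol is 0, push 1 on it, and enter return mode.

In *return mode* it applies the following rules.

5. If the tally is nonempty, pop it and push 0 on the counter.
6. Otherwise, reinitialise $U$ on $w$ in one move and enter carry mode. This move is called **paid**.

Thus the supervisor increments a binary counter and is paid once per increment. A carry of length $k$ runs $U$ from scratch for $k$ steps.

Put $\pi_a(t)=(t+2a+1)/7$ and $I_a=\pi_a[0,1]$ for $a=0,1,2$. Encode a stack $a_1\dots a_k$, top symbol first, by

$$\langle a_1\dots a_k\rangle=\pi_{a_1}\cdots\pi_{a_k}\pi_2(1/2).$$

For an arbitrary real number, membership of $I_0$, $I_1$ or $I_2$ is read as top symbol 0, top symbol 1, or "empty". Pushing and popping $a$ are $\pi_a$ and $\pi_a^{-1}$. Assign disjoint closed rational intervals in $[0,1]$ to the control states, which are pairs consisting of a mode and a state of $U$. Encode each control state by the midpoint of its interval.

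Each combination of a control state and four top symbols that admits a move defines a closed box $B\subset[0,1]^5$. The boxes are disjoint, and the move is an affine map $f_B:B\to[0,1]^5$. Let $f$ be the resulting partial map and $\theta^*$ the code of the starting configuration. The input enters only through the constant $\xi=\langle w\rangle$ in rules 2 and 6. We allow any $\xi\in[0,1]$ in the definition of $f$.

**Lemma 6.** *If $U$ accepts $w$, the number of paid moves is uniformly bounded over all orbits of $f$. If $U$ rejects $w$, then $\theta^*$ is periodic, at least a quarter of the moves in its period $P$ are paid, and $f^P$ is constant near $\theta^*$.*

*Proof.* Let $U$ halt after $m\ge1$ steps.

Suppose it accepts. Any real counter has a maximal, possibly infinite, string of bits that can be popped from it. Define its *value* by reading the first $m$ bits, least significant first, padding with zeros if needed. After a paid move, $U$ is correctly initialised and the tally lies in $I_2$. If another paid move follows, the intervening carry has some length $k<m$, and the value increases by exactly one. Hence there are at most $2^m$ paid moves.

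Suppose it rejects, and put $J=2^m-1$. From $\theta^*$ the supervisor completes $J$ increments, makes $m$ carry moves, and restarts. An increment with carry length $k$ takes $2k+2$ moves, and the $J$ carry lengths sum to $J-m$. So

$$P=2(J-m)+2J+m+1\le4J.$$

This orbit lies in the interiors of the boxes, and its last move is a constant map. ∎

### 4.2 Homogenisation

Let $\gamma>1$ satisfy $\gamma^4<3/2$. Give a box the gain $g_B=\gamma^4$ if its move is paid, and $g_B=\gamma^{-1}$ otherwise.

Write $v=(h,a,b)\in\mathbb R_+\times\mathbb R_+\times\mathbb R_+^5$. Here $h$ is a scale, $b/h$ is a configuration, and $a$ is an alarm that flags invalid states. For $B=\prod_i[l_i,m_i]$, put

$$d_B=\min_i\min\{b_i-l_ih,\ m_ih-b_i\}.$$

The expression $\hat f_B=g_B\cdot(h,\,hf_B(b/h))$ extends to a linear function of $(h,b)$. Define

$$(G_0,\dots,G_5)=\max_B\bigl(\hat f_B-Md_B^-\mathbf 1\bigr).$$

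Fix an integer $M$, independent of $\xi$ and $\gamma$, so large that:

- $G=\hat f_B$ whenever $h>0$ and $b/h\in B$;
- the code of any configuration that admits a move has distance more than $2/M$ from the boundary of its box.

The first condition can be met because the boxes are a positive distance apart. The second can be met because a stack code in $I_a$ is at least $1/49$ from the endpoints.

Define $F(h,a,b)=(h',a',b')$ by

$$\begin{aligned}
h'&=\bigl(\min\{G_0,\ \gamma^4h,\ 4(h-a)\}\bigr)^+,\\
b_i'&=\bigl(\min\{G_i,h'\}\bigr)^+,\\
a'&=\min\bigl\{h',\ 8(a-h/4)^++(2h-M\max\nolimits_Bd_B)^+\bigr\}.
\end{aligned}$$

**Lemma 7.** *The map $F:\mathbb R^7_+\to\mathbb R^7_+$ is continuous and positively homogeneous, and $|F(v)|=h'\le\gamma^4h$. Moreover:*

1. *If $U$ accepts $w$, there is $C$ with $|F^j(v)|\le C\gamma^{-j}|v|$ for all $v$ and $j$.*
2. *If $U$ rejects $w$, put $v^*=(1,0,\theta^*)$. There are $g_1,\dots,g_P\in\{\gamma^{-1},\gamma^4\}$ with product $\rho>1$ such that, for $v$ near $v^*$, the first coordinate of $F^j(v)$ is $g_1\cdots g_jh$ for $j\le P$, and $F^P(v)=\rho hv^*$.*
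3. *For some $L\ge4$,*
$$F(v)=\bigl(W_L(\cdots(W_1v)^+\cdots)^+\bigr)^+.$$
*The number and sizes of the matrices are fixed. Their entries are polynomials in $\xi,\gamma,\gamma^{-1}$ with rational coefficients.*

*Proof.* The opening assertions follow from the formulas.

Call $v$ *regular* if $h>0$, $a\le h/2$, and $b/h$ lies in a box $B$. In that case $h'=g_Bh$ and $b'/h'=f(b/h)$. If $v$ is not regular, then $a'=h'$, and hence $F^2(v)=0$. So if $F^j(v)\ne0$, the first $j-1$ steps follow an orbit of $f$. Lemma 6 now gives (1).

Near the orbit of $v^*$, the alarm is reset to zero at every step, so the orbit stays regular. At least a quarter of the gains equal $\gamma^4$, so $\rho\ge\gamma^{P/4}$. This gives (2).

For (3), use $\max\{s,t\}=s+(t-s)^+$, and carry each intermediate quantity $t$ through the layers as the pair $(t^+,(-t)^+)$. Add identity layers if necessary. ∎

## 5. A relay circuit that iterates $F$

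### 5.1 Constants and the target recursion

Let $\omega\ge1$ be an integer bounding every $|W_j|$, uniformly in $\xi$ and $\gamma$. Put

$$\kappa=2\omega^L,\qquad S=20\omega\kappa,\qquad C_1=7200L\omega S,\qquad K=20L\omega C_1,$$

$$\eta=10^{-4}/L,\qquad \varepsilon=\eta/(8LK).$$

Set $\kappa_j=\kappa$ for $1\le j<L$, and $\kappa_L=1$. Define

$$\psi_g(\mu)=g^{-1}\bigl((1-\varepsilon)\mu+\varepsilon\bigr)+\varepsilon.$$

The map $\psi_1$ is a contraction with fixed point 2. We now fix a rational $\gamma>1$ so close to 1 that $\gamma^4<3/2$, $\gamma(1-\varepsilon)<1$, and

$$\psi_g[3/2,3]\subset(3/2,3)\qquad\text{for }\gamma^{-1}\le g\le\gamma^4.$$

None of these constants depends on $w$.

The circuit will iterate the positively homogeneous map $\Phi(v,\ell)=(v',\ell')$ given by

$$v'=\min\{F(v),\ell\mathbf 1\},\qquad \ell'=\ell+\varepsilon(h+h'-\ell). \tag{8}$$

From now on $h$ and $h'$ denote the first coordinates of $v$ and $v'$. The domain $\{\ell>0,\ 0\le v\le2\ell\mathbf 1\}$ is invariant.

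**Lemma 8.** *If $U$ accepts $w$, there is $C$ such that every orbit of $\Phi$ has $\ell_j\le C\gamma^{-j}\ell_0$.*

*If $U$ rejects $w$, there is $\mu^*\in(3/2,3)$ with $\Phi^P(v^*,\mu^*)=\rho(v^*,\mu^*)$. Moreover,*

$$\Phi^{kP}(v,\ell)/(\rho^kh)\to(v^*,\mu^*)$$

*whenever $v$ is near $v^*$ and $\ell/h\in[3/2,3]$.*

*Proof.* While $h_j>0$, put $\mu_j=\ell_j/h_j$. Then $\mu_{j+1}=\psi_g(\mu_j)$ with $g=h_{j+1}/h_j\le\gamma^4$. If $\mu_j\ge3/2$ or $h_j=0$, the minimum in (8) is inactive.

Since $\mu_{j+1}\ge\psi_{\gamma^4}(\mu_j)$, the minimum is inactive after a fixed number of steps. In the accepting case, Lemma 7 then gives $h_j\le C\gamma^{-j}\ell_0$. The bound on $\ell_j$ follows from $1-\varepsilon<\gamma^{-1}$.

In the rejecting case, $\mu_j$ stays in $[3/2,3]$, so $v_{kP}=\rho^khv^*$ for $k\ge1$. The numbers $\mu_{kP}$ converge to the fixed point $\mu^*$ of the contraction $\psi_{g_P}\circ\dots\circ\psi_{g_1}$. ∎

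### 5.2 The circuit

The circuit has a clock, timers and memory cells. We write $x$ for its full state and $\sigma_u$ for the signal of a coordinate $u$. Every right-hand side below is affine in the signals, so the circuit has the form (6).

**Clock.** The clock coordinates satisfy

$$\dot\alpha=-\sigma_\beta,\qquad \dot\beta=\sigma_\alpha+4L\varepsilon\,o_*,$$

where $o_*$ is a cell output, defined below, with $|o_*|\le2K$. The amplitude $r=|\alpha|+|\beta|$ satisfies

$$\dot r=4L\varepsilon\,\sigma_\beta o_*,\qquad |\dot r|\le\eta. \tag{9}$$

While $r>0$, the clock rotates and crosses the axes transversally. A *cycle* starts when $\alpha=0>\beta$. In its first half $\alpha>0$, and in its second half $\alpha<0$. The coordinate $\beta$ changes sign at the midpoint of each half, and that half lasts twice the value of $r$ at its midpoint.

**Timers.** For $1\le k\le6L$, let

$$\dot q_k=\frac k{8L}\cdot\frac{1+\sigma_\alpha}2-\frac{1-\sigma_\alpha}2+p_k,\qquad p_k=1-\sigma_{q_k}.$$

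Put $q_0=0$, $p_0=(1-\sigma_\alpha)/2$ and $\chi_k=p_{k-1}-p_k$. Then

$$\frac d{dt}(q_k-q_{k-1})=\frac{1+\sigma_\alpha}{16L}-\chi_k. \tag{10}$$

Suppose a cycle starts with $q=0$ and its first half lasts $8L\ell$. During that half, $q_k$ rises to $k\ell$. In the second half, which lasts more than $6L\ell$, it falls at unit speed and then stays at zero with $p_k=1$. Thus $\chi_k$ is the indicator of the $k$th interval of length $\ell$ in the second half. We call this interval *tick $k$*.

**Cells.** Layer $j$, for $1\le j\le L$, has one cell for each row of $W_j$. Layer indices are taken modulo $L$, and tick indices modulo $6L$. A cell has two coordinates $u,\bar u$. Its *content* and *output* are

$$D=\bar u-u,\qquad o=K(\sigma_{\bar u}-\sigma_u).$$

Write $D_j$ and $o_j$ for the corresponding vectors in layer $j$, and let $o_*$ be the first coordinate of $o_L$. The *input* $I$ of a cell in layer $j$ is its coordinate of $W_jo_{j-1}$. The cell obeys

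$$\dot{\bar u}=\varphi_j+I+K(1-\sigma_{\bar u}),\qquad \dot u=\varphi_j-\kappa_j\chi_{6j-4}+I+K(1-\sigma_u),$$

where

$$\varphi_j=-K(\chi_{6j-5}+\chi_{6j+3})+S(\chi_{6j-4}-\chi_{6j-1}+\chi_{6j}+\chi_{6j+4}).$$

These equations describe the following schedule, for $j=1,\dots,L$.

| Tick | Layer | Action | Imposed velocity |
|---|---|---|---|
| $6j-5$ | $j$ | flush | $-K$ |
| $6j-4$ | $j$ | prime | $S$ for $\bar u$, and $S-\kappa_j$ for $u$ |
| $6j-3$ | $j-1$ | flush | $-K$ |
| $6j-2$ | $j-1$ | lift | $S$ |
| $6j-1$ | $j$ | lower | $-S$ |
| $6j$ | $j$ | lift | $S$ |

Both coordinates receive the same input, and $\operatorname{Sgn}$ is monotone. Hence

$$\dot D=\kappa_j\chi_{6j-4}-o,\qquad oD\ge0. \tag{11}$$

So a cell can produce output only by spending its content, whatever its input. This is what will allow the circuit to recover from an arbitrary initial state.

A state is **ready with data $(v,\ell)$**, where $\ell>0$, if:

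- $\alpha=0$, $\beta=-4L\ell$ and $q=0$;
- every cell coordinate lies in $[S\ell/2,K\ell/2]$;
- $0\le D_j\le2\kappa_j\ell\mathbf 1$ for every $j$, and $D_L=v$.

### 5.3 One cycle

**Lemma 9.** *From a ready state with data $(v,\ell)$, every solution reaches after one cycle a ready state with data $\Phi(v,\ell)$. This end state is a continuous, positively homogeneous function of $(v,\ell)$ alone.*

*Proof.* A cell with positive coordinates has zero output. So the cells do not move during the first half, which lasts exactly $8L\ell$. The ticks therefore have length $\ell$.

The ticks come in pairs, in which one layer is pushed down and then up. As long as the other layers are positive, that layer has zero input. Its coordinates move with the imposed velocities, except that they stop at zero on the way down.

On the way down, each content decreases and stays nonnegative. By (11), the total output equals this decrease, which is at most $2\kappa\ell$. On the way up, the output is zero. So each pair of ticks displaces the next layer by at most $2\omega\kappa\ell=S\ell/10$, without changing its contents.

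Each layer has three pairs of ticks. Its coordinates start in $[S\ell/2,K\ell/2]$, and after each of its own pairs they lie in $[(S-\kappa)\ell,\,1.1S\ell]$. Consequently no layer reaches zero outside its own ticks, which justifies the description above. These bounds also show that every flush brings its layer to zero.

Now follow the six ticks in the table. After priming, each cell of layer $j$ is at $(u,\bar u)=((S-\kappa_j)\ell,S\ell)$. Flushing layer $j-1$ adds to both coordinates the corresponding entry $y$ of $W_jD_{j-1}$, where $D_{j-1}$ is the content before that flush. Lowering then gives $((y-\kappa_j\ell)^+,y^+)$. The new content is therefore

$$D_j=\min\{(W_jD_{j-1})^+,\ \kappa_j\ell\mathbf 1\}.$$

For $j<L$ the minimum is inactive, because $\omega^j|v|\le\kappa\ell$. Thus the final content of layer $L$ is $v'=\min\{F(v),\ell\mathbf 1\}$.

The output $o_*$ has integral $h$ in tick 3 and integral $\ell-h'$ in tick $6L-1$, and it vanishes otherwise. These ticks lie on opposite sides of the midpoint of the second half, so $\sigma_\beta=1$ in the first and $\sigma_\beta=-1$ in the second. By (9), the final amplitude is $4L\ell'$, with $\ell'$ as in (8).

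At the end of the cycle:

- layer 1 has $u=\bar u=S\ell\mathbf 1+W_1(\ell\mathbf 1-v')$;
- layers $2,\dots,L-1$ have $u=\bar u=S\ell\mathbf 1$;
- layer $L$ has $\bar u=S\ell\mathbf 1+F(v)$ and $u=\bar u-v'$.

Since $|\ell'-\ell|\le2\varepsilon\ell$, this state is ready. ∎

### 5.4 Recovery from arbitrary states

**Lemma 10.** *There is $C_2$ such that, for every solution and every $t\ge C_2|x(0)|$:*

1. *$|x(t)|\le C_1r(t)$;*
2. *if a cycle starts at $t$, then $x(t)$ is ready.*

*Proof.* All velocities are bounded, so $|x|=O(|x(0)|)$ at times of order $|x(0)|$. Steps 1 and 2 do not assume $r>0$.

**Step 1: timers.** The equation for $\beta$ and (9) give

$$\Bigl|\int_s^t\sigma_\alpha\Bigr|\le2\min\{r(s),r(t)\}+2\eta(t-s). \tag{12}$$

A negative timer increases at rate at least 1, so all timers are nonnegative from time $|x(0)|$ on. If $q_k>0$ on $(s,t)$, then $\dot q_k\le-\frac18+\frac78\sigma_\alpha$ there, and hence

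$$q_k(t)\le q_k(s)-\frac{t-s}{10}+2\min\{r(s),r(t)\}.$$

So each timer vanishes somewhere in $[|x(0)|,t_1]$, for some $t_1=O(|x(0)|)$. Applying the inequality from the last zero before $t$ gives, for $t\ge t_1$,

$$0\le q_k(t)\le2r(t),\qquad q_k\text{ vanishes somewhere in }[t-20r(t),\,t]. \tag{13}$$

When $q_{k-1}>q_k\ge0$, we have $\chi_k\le0$, so $q_k-q_{k-1}$ is nondecreasing by (10). Since $q_{k-1}\le q_k$ at a zero of $q_{k-1}$, this ordering holds from $t_1$ on.

Where $q_k>0$, we have $\chi_k=p_{k-1}\ge0$. Where $q_k=0$, also $q_{k-1}=0$, and (10) gives $\chi_k\ge0$ almost everywhere. Thus, after $t_1$,

$$\chi_k\ge0,\qquad \sum_k\chi_k\le p_0\le1.$$

For $t_1\le s<t$, equations (10), (12) and (13) give $\int_s^t\chi_k\ge(t-s)/(20L)-3r(t)$. In particular,

$$\int_s^t\chi_k\ge\frac{t-s}{40L}\qquad\text{if }\ r(t)\le\frac{t-s}{120L}. \tag{14}$$

**Step 2: cells.** Work after time $t_1$. For a cell in layer $j$, put $E=|u|+|\bar u|$ and $\phi=\chi_{6j-5}+\chi_{6j+3}$. Let $V$ be the maximum of $E$ over all cells. Almost everywhere,

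$$\frac d{dt}|D|\le\kappa_j\chi_{6j-4}-|o|,\qquad \dot E\le2|I|+2S-K\phi\,\mathbf 1_{\{E>0\}}. \tag{15}$$

The first inequality follows from (11). For the second, a positive coordinate has velocity at most $-K\phi+S+|I|$, and a negative one has velocity at least $K-S-|I|$.

On $[s,s+\tau]$, the first inequality gives $\int|o|\le V(s)+\kappa\tau$ for every cell. Hence $\int|I|\le\omega(V(s)+\kappa\tau)$, and

$$E(s+\tau)+K\int_s^{s+\tau}\phi\,\mathbf 1_{\{E>0\}}\le3\omega V(s)+3S\tau. \tag{16}$$

We claim that

$$V(s)\le6S\tau\ \text{ and }\ r\le\frac{\tau}{120L}\text{ on }[s,s+2\tau]\quad\Longrightarrow\quad V(s+2\tau)\le3S\tau. \tag{17}$$

Indeed, $K/(40L)>18\omega S+6S$. By (14), and by (16) on $[s,s+2\tau]$, every cell therefore visits $(0,0)$ in each half of this interval. The first visit gives $|D(s+\tau)|\le\kappa\tau$. On the second half we then have $\int|o|\le2\kappa\tau$ and $\int|I|\le2\omega\kappa\tau$. Integrating (15) from the second visit gives $V(s+2\tau)\le(4\omega\kappa+2S)\tau\le3S\tau$.

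Now let $t\ge t_2:=t_1+V(t_1)$, and note that $t_2=O(|x(0)|)$. Put

$$\tau_i=2^{-i}(t-t_1)/4,\qquad s_i=t-4\tau_i.$$

Then $V(s_0)\le6S\tau_0$. As long as $\tau_i\ge240Lr(t)$, (9) gives $r\le\tau_i/(120L)$ on $[s_i,t]$, and (17) gives $V(s_{i+1})\le6S\tau_{i+1}$.

If $r(t)=0$, the induction never stops and $V(t)=0$. Otherwise, at the first $i$ with $\tau_i<240Lr(t)$, inequality (16) gives

$$V(t)\le30\omega S\tau_i\le C_1r(t).$$

Together with (13), this proves (1).

**Step 3: readiness.** Suppose a cycle starts at $t$, and put $\ell=r(t)/(4L)$. Since $r(t)\le2|x(0)|+\eta t$, we can choose $C_2$ so that $t-50r(t)\ge t_2$. On $[t-50r(t),t]$, the amplitude is within 1% of $r(t)$. So the clock is rotating there, and each half-cycle has length within 1% of $2r(t)$.

By (13), each timer vanishes somewhere in $[t-41r(t),t-20r(t)]$. A timer that vanishes during a cycle also vanishes at its end: it rises at speed at most $3/4$ in the first half, and falls at speed 1 until zero in the second. Hence $q=0$ at $t$ and at the starts of the two preceding cycles. In those two cycles the $\chi_k$ are indicators of ticks, with lengths in $[0.9\ell,1.1\ell]$.

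On a flush tick of length $\tau$, part (1) bounds the right side of (16) by $(15L\omega C_1+3S)\tau<K\tau$. So every cell visits $(0,0)$ during each of its flushes in these two cycles. Every priming is immediately preceded by a flush. By (11), it follows that $0\le D\le1.1\kappa_j\ell$ throughout the last cycle.

Over the last cycle, (15) now gives $\int|o|\le2.2\kappa\ell$ and $\int|I|\le0.11S\ell$. A negative coordinate has velocity at least $-|I|$. So after its first flush in this cycle, a coordinate stays above $-0.11S\ell$. The last tick addressed to its layer is a lift, which contributes at least $0.9S\ell$. Its value at $t$ is therefore at least

$$(0.9-0.22)S\ell>S\ell/2.$$

By (1), it is at most $4LC_1\ell\le K\ell/2$. Thus $x(t)$ is ready. ∎

### 5.5 The dichotomy

**Proposition 11.** *The circuit is draining if $U$ accepts $w$, and escaping if $U$ rejects $w$.*

*Proof.* Suppose $U$ accepts. Let $t\ge C_2|x(0)|$ and $r(t)>0$. A cycle starts within time $5r(t)$, and the state is then ready by Lemma 10. By Lemmas 8 and 9, the subsequent amplitudes and cycle lengths are at most $C\gamma^{-j}r(t)$. So $r$ reaches zero within time $C'r(t)$, and stays below $C'r(t)$ until then.

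After time $C_2|x(0)|$, the amplitude cannot leave zero. Indeed, suppose $r(s)>0$ after such a zero, and let $t$ decrease to the last zero before $s$. Then $r(s)\le C'r(t)\to0$, a contradiction. Thus $r$ vanishes permanently after time $O(|x(0)|)$. By Lemma 10, so does $x$.

Now suppose $U$ rejects. Let $\Xi(v,\ell)$ be the state reached after $P$ cycles from a ready state with data $(v,\ell)$. By Lemma 9, $\Xi$ is continuous and positively homogeneous. Put

$$x^*=\Xi(v^*,\mu^*)/\rho.$$

This state is ready with data $(v^*,\mu^*)$.

Call a solution *good* if it never vanishes and $x(t_j)/\lambda_j\to x^*$ for some $t_j,\lambda_j\to\infty$. By Lemmas 8 and 9, a solution is good if it starts from a ready state with data sufficiently close to a given positive multiple of $(v^*,\mu^*)$.

Suppose there were solutions $x^i$, none of them good, with $x^i(0)\to x^*$. A subsequence converges locally uniformly to a solution $x$ starting at $x^*$. Choose $k$ so that $x$ completes $kP$ cycles at a time $t>C_2|x^*|+1$.

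The clock crosses $\{\alpha=0\}$ transversally at $t$. So, for large $i$, the solution $x^i$ starts a cycle at a time $t^i\to t$, and has not vanished before. By Lemma 10, $x^i(t^i)$ is ready. Its data converge to $\rho^k(v^*,\mu^*)$. Hence $x^i$ is good for large $i$, a contradiction. ∎

## 6. Proofs of the theorems

The circuit has a fixed dimension $d$, and its coefficients are polynomials in $\xi$ with rational coefficients. Rescale them by one rational factor that is small enough for all $\xi\in[0,1]$, and apply (7). This gives an $n\times n$ matrix $A(\xi)$ of rational functions over $\mathbb Q$, with $n=2d$, which is positive on $[0,1]$.

The rational matrix $A_w=A(\langle w\rangle)$ is computable from $w$. Propositions 4, 5 and 11 give the following.

- If $U$ accepts $w$, then $A_w$ is draining and has robust coexistence.
- If $U$ rejects $w$, then $A_w$ is escaping and has robust extinction.

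**Proof of Theorem 1.** The last assertion follows from (U1). For the first, it suffices to show that (P1)–(P4) all hold near a matrix with robust coexistence, and all fail near one with robust extinction.

Assume (2). Taking $N=0$ gives (P1). For a noise, the supremum in (2) is stochastically dominated by

$$R=\sup_{s\le0}\bigl(|N(s)|-\delta|s|\bigr),$$

which is almost surely finite. This gives (P2).

Applied to solutions started in the remote past, (2) shows that the random compact set $\{|\log X|\le C(1+R)\}$ pullback absorbs every set that is bounded in logarithmic coordinates. A continuous random dynamical system with such an absorbing set has a pullback attractor [6, Theorem 3.11]. This gives (P3).

For Brownian noise, $X$ is a Feller process whose laws are tight in $(0,\infty)^n$. The Krylov–Bogoliubov theorem gives (P4).

Now assume robust extinction. Taking $N=0$ in (3) contradicts (P1). For any noise,

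$$\mathbb P\bigl(|N(t)|\le\delta(H+t)\text{ for all }t\ge0\bigr)\to1\qquad(H\to\infty).$$

So there is an open set of initial states from which $\min_iX_i(t)\to0$ with probability at least $1/2$. This contradicts (P2). It also contradicts (P3), because pullback attraction implies forward attraction in probability, and hence (P2).

A nondegenerate diffusion reaches this open set with positive probability from every initial state. So $\min_iX_i(t)\to0$ with positive probability from every initial state. By Poincaré recurrence, (P4) fails. ∎

**Proof of Theorem 2.** We use two standard facts [23]: a definable set has nowhere dense boundary, and a definable subset of $\mathbb R$ is a finite union of points and intervals.

Suppose the conclusion fails, and let $\mathcal E'$ be the closure of the interior of $\mathcal E$. If $w$ is accepted, some neighbourhood of $A_w$ misses the interior of the complement of $\mathcal E$, so $A_w\in\mathcal E'$. If $w$ is rejected, some neighbourhood of $A_w$ misses the interior of $\mathcal E$, so $A_w\notin\mathcal E'$.

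By (U2), the definable set $\{\xi\in[0,1]:A(\xi)\in\mathcal E'\}$ contains $\langle0^k\rangle$ exactly when $k$ is even. The sequence $\langle0^k\rangle$ is strictly decreasing, so this set has infinitely many components. This is a contradiction. ∎

**Proof of Theorem 3.** A positive matrix is completely-$\mathcal S$, so the reflecting Brownian motion exists and is unique in law [21]. It is a reflected solution of (4) with Brownian $N$.

If $w$ is accepted, every fluid path of $A_w$ tends to zero. By the theorem of Dupuis and Williams [8], this implies positive recurrence for every nonsingular covariance.

If $w$ is rejected, there are unbounded fluid paths. By the remark after Proposition 4, the reflecting Brownian motion started at $Hz^*$, for large $H$, satisfies $|Z(t)|\ge\delta(H+t)$ for all $t$ with positive probability. So it is not recurrent. With (U1), this proves (1) and (2).

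For (3), choose a rational ready state $x_w$ with data $(v^*,2)$. Such a state is computable from $w$. Let

$$z_w=\operatorname{diag}(b)^{-1}(2x_w^-,2x_w^+),$$

with $b$ as in (7). Fluid paths from $z_w$ exist, by compactness applied to (1) with $N=0$. By the proof of Proposition 5, they correspond to solutions of the circuit starting at $x_w$. If $w$ is accepted, they all tend to zero. If $w$ is rejected, they are all unbounded, by Lemmas 8 and 9. Again (U1) applies. ∎
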